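\documentclass[10pt]{article}

\usepackage{geometry,amssymb,amsmath,amsthm,esint}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\SL}{\mathrm{SL}_d}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title{Partial regularity of Lipschitz minimizers in incompressible elasticity in two and three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Lipschitz minimizers of strongly quasiconvex energies under the constraint $\det Du=1$ are $C^{1,\alpha}$ outside a closed set of Hausdorff dimension less than $d$, for $d=2,3$. This extends a planar theorem of Evans and Gariepy to three dimensions and removes its nondegeneracy hypothesis. The main step is a cut-off which joins an incompressible map to an affine one, keeps the constraint exactly, and obeys the usual $H^1$ estimate. It is built from nonlinear versions of the bubble functions used for divergence-free finite elements on barycentric refinements.
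\end{abstract}

\section{Introduction}

Evans \cite{Evans} proved that minimizers of strongly quasiconvex integrals $\int W(Du)$ are $C^{1,\alpha}$ outside a closed null set. His theorem does not cover incompressible elasticity, where all deformations satisfy $\det Du=1$. In \cite{EG}, Evans and Gariepy obtained partial regularity under this constraint in the plane, for Lipschitz minimizers that satisfy a nondegeneracy condition. Their strategy is to describe an area-preserving map by a scalar generating function. This device requires the nondegeneracy condition, and it is not available in three dimensions. Other work has produced the pressure and the Euler--Lagrange equations, and has derived planar regularity from further a priori hypotheses \cite{BOP,CK,Kar}. To our knowledge, partial regularity in three dimensions has remained open, even for Lipschitz minimizers of the neo-Hookean energy $\int|Du|^2$. We refer to \cite{Ball} for the regularity problem in elasticity.

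In this paper we settle the problem for Lipschitz minimizers. We show in Theorem \ref{thm:main} that, for $d=2,3$ and any strongly quasiconvex $W$ of class $C^2$, such a minimizer is $C^{1,\alpha}$ on an open set whose complement has Hausdorff dimension less than $d$. No nondegeneracy or injectivity is assumed, and quasiconvexity is required only for incompressible test maps. The bound on the dimension is the constrained analogue of a theorem of Kristensen and Mingione \cite{KM}.

The difficulty lies in the Caccioppoli inequality. Its usual proof compares $u$ with $\chi u+(1-\chi)a$, where $a$ is affine and $\chi$ is a cut-off function. The Jacobian of this map can change sign. Even if it is bounded away from zero, it is only an $L^\infty$ function, and such a function need not be the Jacobian of a bi-Lipschitz map \cite{BK,McM}.

We get around this with an idea from finite element theory. Guzm\'an and Neilan \cite{GN} split each simplex of a mesh at an interior point and invert the divergence on the split simplex with zero boundary values. Face bubbles then carry the mean values from one simplex to the next. The resulting right inverse is local and acts on finite-dimensional spaces, so it is bounded in all $L^p$ norms at once. In the lowest degree their local solution is $\lambda_0s$, where $\lambda_0$ is the hat function of the split point and $s\in\R^d$. Its gradient has rank one, and therefore
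\begin{equation}\label{eq:key}
\det D(\id+\lambda_0s)=1+\dive(\lambda_0s).
\end{equation}
So the same field solves the nonlinear equation exactly. We combine it with a rank-one face bubble to correct piecewise constant Jacobians, with simultaneous bounds in $W^{1,\infty}$ and $H^1$.

To apply the correction, we first replace $u$ in a shell by a piecewise affine map with positive Jacobian on a Whitney mesh. Here we follow the finiteness method of Carleson \cite{Carleson} and of Tukia and V\"ais\"al\"a \cite{TV}, and this is the step that requires $d\le3$. Several other ingredients have precedents. Avila \cite{Avila} moves mass between Whitney cubes to smooth $C^1$ conservative maps. Piecewise affine versions of Moser's theorem \cite{Moser} appear in \cite{HP}. A cut-off for planar bi-Lipschitz maps, without the constraint, is given in \cite{BenK}. We stress that the Lipschitz bound is a hypothesis, as it is in \cite{EG}. We do not prove that the minimizers supplied by the direct method satisfy it.

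Section \ref{sec:prelim} fixes notation and lists the results that we quote. The Jacobian correction is constructed in Section \ref{sec:jac}, and the piecewise affine replacement in Section \ref{sec:whitney}. They are combined into the cut-off in Section \ref{sec:cutoff}. Section \ref{sec:reg} contains the regularity theorem.

\section{Notation and Preliminaries}\label{sec:prelim}

Throughout, $d\in\{2,3\}$, $Q_r(x)=x+(-r,r)^d$ and $Q_r=Q_r(0)$. Matrices carry the Frobenius norm, and $\SL$ is the set of real $d\times d$ matrices with determinant one. A locally Lipschitz map $v$ is \emph{incompressible} if $\det Dv=1$ almost everywhere. We write PL for continuous and piecewise affine on a locally finite triangulation.

We fix $W\in C^2(\R^{d\times d})$ and assume that there is $\gamma>0$ such that
\begin{equation}\label{eq:qc}
\int_{Q_1}\big(W(Dv)-W(A)\big)\ge\gamma\int_{Q_1}|Dv-A|^2
\end{equation}
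for all $A\in\SL$ and all incompressible Lipschitz maps $v$ with $v(x)=Ax$ on $\partial Q_1$. By scaling, the same holds on every cube.

\begin{definition}
Let $\Omega\subset\R^d$ be open. An incompressible map $u:\Omega\to\R^d$ is a \emph{minimizer} if
$\int_\Omega (W(Dv)-W(Du))\ge0$ for every incompressible $v$ that equals $u$ outside a compact subset of $\Omega$.
\end{definition}

We will use three classical results.

\begin{itemize}
\item[(R)] (Reshetnyak; see \cite[Chapters I and II]{Rickman}.) Let $f$ be locally Lipschitz on an open set $V$, with $|Df|\le\Lambda$ and $\det Df\ge1/\Lambda$ almost everywhere. Then $f$ is open, discrete and sense-preserving. In particular, if $B\Subset V$ is a ball and $y\notin f(\partial B)$, then $y$ has at most $\deg(f,B,y)$ preimages in $B$. If $f$ is injective, then $f^{-1}\in W^{1,d}_{\rm loc}$ and $D(f^{-1})=(Df)^{-1}\circ f^{-1}$ almost everywhere.

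\item[(EK)] (Edwards and Kirby \cite[Theorem 5.1]{EK}.) Let $V\subset\R^d$ be open, $Z\subset V$ compact and $\kappa>0$. There is $\delta>0$ such that every embedding $f:V\to\R^d$ with $|f-\id|\le\delta$ agrees on $Z$ with a homeomorphism $\vartheta$ of $\R^d$ that satisfies $|\vartheta-\id|\le\kappa$ and is the identity outside $V$.

\item[(M)] (Moise and Bing; see \cite{Moise,Bing,Hamilton}.) Let $d\le3$ and $\kappa>0$. If an embedding $f$ of an open set $V\subset\R^d$ into $\R^d$ is PL near a compact set $P\subset V$, then there is a PL embedding $f':V\to\R^d$ with $f'=f$ on $P$ and $|f'-f|\le\kappa$.
\end{itemize}

\begin{lemma}\label{lem:inj}
Let $f$ be as in {\rm(R)}, and suppose that $|f-u|\le\delta$ on $V$, where $u$ is $L$-bi-Lipschitz and $\delta>0$. Then $f$ is injective on $\{x:\overline B(x,3L\delta)\subset V\}$.
\end{lemma}

\begin{proof}
Let $x,x'$ lie in this set with $f(x)=f(x')=y$, and put $B=B(x,3L\delta)$. We have $|u(x)-u(x')|\le2\delta$, so $x'\in B$. On $\partial B$ we have $|u-y|\ge2\delta>|f-u|$. Hence $\deg(f,B,y)=\deg(u,B,y)\le1$, and $x=x'$ by (R).
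\end{proof}

\section{Prescribing a piecewise constant Jacobian}\label{sec:jac}

Let $\cS$ be a locally finite, conforming, shape regular triangulation of an open set $U\subset\R^d$, in which simplices that touch have comparable diameters. Let $\Sigma$ be a union of $(d-1)$-dimensional faces of $\cS$. We split each $T\in\cS$ at its incenter $x_T$. For a $(d-1)$-dimensional face $F$ of $T$, let $T_F$ be the convex hull of $F$ and $x_T$. The simplices $T_F$ form the refined mesh $\cS^r$.

We need two averaging operators on functions that are piecewise constant on $\cS^r$. The operator $\Pi_1$ takes the mean over each $T\in\cS$. The operator $\Pi_2$ takes the mean over $T_F\cup T'_F$ when $F=T\cap T'$ is not contained in $\Sigma$, and it leaves the value on $T_F$ unchanged when $F\subset\Sigma$. The goal of this section is the following result.

\begin{theorem}\label{thm:jac}
Let $\Lambda\ge1$, and let $\psi$ be piecewise constant on $\cS^r$ with
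\[
|\psi|\le\Lambda,\qquad \Pi_2\psi=0,\qquad J:=1+\Pi_1\psi\ge1/\Lambda .
\]
Then there is a PL homeomorphism $\Phi:U\to U$, equal to the identity on $\Sigma$, with
\begin{equation}\label{eq:jac}
\det D\Phi=J,\qquad |D\Phi|+|D\Phi^{-1}|\le C,\qquad \|D\Phi-I\|_{L^2(U)}\le C\|\psi\|_{L^2(U)}.
\end{equation}
Moreover, $x$ and $\Phi(x)$ are joined by a chain of at most $C$ touching simplices. The constant $C$ depends only on $\Lambda$ and the regularity constants of $\cS$.
\end{theorem}

The proof rests on two local lemmas. The first is the case $k=1$ of \cite[Theorem 3.1]{GN}, read through \eqref{eq:key}.

\begin{lemma}\label{lem:split}
Let $\rho>0$ be constant on each $T_F\subset T$, with mean one over $T$. There is a PL homeomorphism $G$ of $T$, equal to the identity on $\partial T$, with
\begin{equation}\label{eq:G}
\det DG=\rho,\qquad |DG-I|\le C\max|\rho-1|,\qquad |DG^{-1}-I|\le C\,\frac{\max|\rho-1|}{\min\rho}.
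\end{equation}
\end{lemma}

\begin{proof}
The barycentric coordinate of $x_T$ that vanishes on $F$ is $|T_F|/|T|$. Let $x_T+s$ be the point with barycentric coordinates $\rho|_{T_F}|T_F|/|T|$. It is interior to $T$, and $|s|\le\diam T\,\max|\rho-1|$. Set $G=\id+\lambda_0s$, where $\lambda_0$ is the hat function of $x_T$ in the split of $T$. Then $G$ maps the split at $x_T$ onto the split at $x_T+s$, and it multiplies the volume of $T_F$ by $\rho$. The bounds follow from $|\nabla\lambda_0|\le C/\diam T$ and
\[
DG=I+s\otimes\nabla\lambda_0,\qquad (DG)^{-1}=I-\rho^{-1}s\otimes\nabla\lambda_0 .\qedhere
\]
\end{proof}

The second lemma provides the face bubble. The use of incenters is taken from \cite{WF}.

\begin{lemma}\label{lem:face}
Let $F=T\cap T'$ and $P=T_F\cup T'_F$. Let $\rho>0$ be constant on $T_F$ and on $T'_F$, with mean one over $P$. There is a PL homeomorphism $G$ of $P$, equal to the identity on $\partial P$, that satisfies \eqref{eq:G}.
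\end{lemma}

\begin{proof}
The orthogonal projections of $x_T$ and $x_{T'}$ onto the hyperplane of $F$ are the points where the inscribed balls touch $F$. The segment $[x_T,x_{T'}]$ crosses the hyperplane at a convex combination $b$ of these two points. Hence $b\in F$ and $P$ is convex, and shape regularity gives $\dist(b,\partial F)\ge c\diam F$.

Triangulate $P$ by joining $b$ to the facets of $P$, and let $\mu$ be the hat function of $b$. Then $|\nabla\mu|\le C/\diam F$. Denote the two values of $\rho$ by $\rho_T$ and $\rho_{T'}$. Since $(b-x_T)/|T_F|=-(b-x_{T'})/|T'_F|$ and $\rho$ has mean one,
\[
s:=(\rho_T-1)(b-x_T)=(\rho_{T'}-1)(b-x_{T'}).
\]
The point $b+s$ lies in the open segment $(x_T,x_{T'})$, so $G=\id+\mu s$ is a homeomorphism of $P$. On $T_F$ we have $\nabla\mu\cdot(b-x_T)=1$, and thus $\det DG=1+s\cdot\nabla\mu=\rho_T$. The same computation applies on $T'_F$. The bounds follow as in Lemma \ref{lem:split}.
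\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:jac}]
Write $G^*\rho=(\rho\circ G)\det DG$. Let $\rho>0$ be piecewise constant on $\cS^r$. Applying Lemma \ref{lem:split} to $\rho/\Pi_1\rho$ on each simplex, and Lemma \ref{lem:face} to $\rho/\Pi_2\rho$ at each face not contained in $\Sigma$, we obtain homeomorphisms $G_1[\rho]$ and $G_2[\rho]$ of $U$. They fix $\Sigma$ pointwise and satisfy
\[
G_i[\rho]^*(\Pi_i\rho)=\rho,\qquad i=1,2 .
\]
Let $n$ be the least integer with $n\ge2\Lambda^2$, and define
\[
J_j=1+\frac jn\,\Pi_1\psi\quad(0\le j\le n),\qquad \rho_j=J_j+\frac1n\,\psi\quad(0\le j<n).
\]
These functions lie between $1/(2\Lambda)$ and $3\Lambda$. Also $\Pi_2\rho_j=\Pi_2J_j$ and $\Pi_1\rho_j=J_{j+1}$. Therefore
\[
\Theta_j=G_2[J_j]^{-1}\circ G_2[\rho_j]\circ G_1[\rho_j]^{-1}\qquad\text{satisfies}\qquad \Theta_j^*J_j=J_{j+1}.
\]
The map $\Phi=\Theta_0\circ\cdots\circ\Theta_{n-1}$ then has $\det D\Phi=\Phi^*J_0=J_n=J$.

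Each of the $3n$ factors of $\Phi$, and its inverse, sends a point of $T$ into $T$ or a neighbor of $T$. By \eqref{eq:G}, its gradient on $T$ differs from $I$ by at most $C\max|\psi|$, with the maximum taken over $T$ and its neighbors. This proves the statement on chains and the uniform bounds. By the chain rule, $|D\Phi-I|\le C\max|\psi|$ on $T$, where the maximum is now taken over the simplices at most $3n+1$ steps from $T$. These are bounded in number and comparable in volume. Squaring and summing over $T$ gives the $L^2$ bound.
\end{proof}

\section{A piecewise affine replacement on Whitney cubes}\label{sec:whitney}

Let $h\le1/2$ be a power of two, and let $r\in h\mathbb Z$ with $1\le r\le2-2h$. From now on
\[
U=Q_{r+2h}\setminus\overline{Q}_r,\qquad \Sigma=\partial Q_{r+h}.
\]
In this section and the next, $u:\overline Q_2\to\R^d$ is incompressible and $L$-bi-Lipschitz, and $g=u-\id$. The constants $c$ and $C$ depend only on $L$, while $C_h$ may also depend on $h$.

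Let $\cW$ be the family of maximal closed dyadic cubes $K\subset U$ with $\dist(K,\partial U)\ge20\diam K$. We denote the center of $K$ by $x_K$, its side by $\ell_K$, and its concentric dilate by $tK$. The following facts are standard. The cubes cover $U$, and $\ell_K$ is comparable to $\dist(K,\partial U)$. The sides of touching cubes differ by a factor of at most two. The cubes $\frac54K$ and $\frac54K'$ meet only if $K$ and $K'$ touch. The cubes $K^*=14K$ lie in $U$ and have bounded overlap. Since $\ell_K<h$, the surface $\Sigma$ is a union of faces of cubes of $\cW$. If $K^*$ meets $\Sigma$, then $\ell_K\ge ch$.

A finite set $\cH$ of hyperplanes determines a triangulation $\cS(\cH)$ of $U$. Cut each $K$ by the hyperplanes of its faces and by the images of $\cH$ under $y\mapsto x_K+\ell_Ky$. This partitions $K$ into relatively open convex cells. Assign to $x\in U$ the intersection of its cells in all the cubes that contain $x$. The sets so obtained partition $U$, and the closure of each is a union of others. In order of increasing dimension, cone each of them from its centroid over its triangulated boundary. The resulting triangulation of $K$ depends only on $\cH$ and on the cubes that touch $K$. Thus only finitely many triangulated cubes occur, up to translation and dilation. In particular, $\cS(\cH)$ has the properties required in Section \ref{sec:jac}, with constants that depend only on $\cH$.

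Set $\bar g_K=0$ if $K^*$ meets $\Sigma$, and $\bar g_K=\fint_{K^*}g$ otherwise. Define
\[
a_K=\frac1{\ell_K}\Big(\fint_{K^*}|g-\bar g_K|^2\Big)^{1/2}.
\]
Poincar\'e's inequality and the bounded overlap give
\begin{equation}\label{eq:sum}
\sum_{K\in\cW}|K|\,a_K^2\le C\int_U|Dg|^2+C_h\int_U|g|^2 .
\end{equation}

\begin{theorem}\label{thm:pl}
There are $c>0$ and a finite set $\cH$, depending only on $L$, with the following property. If $|g|\le ch$, then there is a continuous map $w:U\to\R^d$, affine on each simplex of $\cS(\cH)$ and equal to the identity on $\Sigma$, such that on every $K\in\cW$
\begin{gather}
|Dw|\le C,\qquad \det Dw\ge1/C,\qquad |w-u|\le\ell_K,\label{eq:pl1}\\
|Dw-I|+\ell_K^{-1}|w-\id-\bar g_K|\le Ca_K .\label{eq:pl2}
\end{gather}
\end{theorem}

We first prove an extension lemma in the spirit of \cite{TV}. A continuous map $f$ on a finite union $P$ of closed cubes is called \emph{$(\Lambda,\cH)$-regular} if, on each component of $\inte P\setminus\bigcup\cH$, it is affine with $|Df|\le\Lambda$ and $\det Df\ge1/\Lambda$.

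\begin{lemma}\label{lem:ext}
Let $R\subset Q_7$ be a closed cube, $P'\subset Q_7$ a finite union of closed cubes, and $P\subset R\cap\inte P'$ a compact set. For every $\eta>0$ there is $\delta>0$ such that, for all $\Lambda$ and $\cH$, there exist $\Lambda'$ and $\cH'$ with the following property.

Let $\hat u:\overline Q_7\to\R^d$ be incompressible and $L$-bi-Lipschitz, and let $f$ be $(\Lambda,\cH)$-regular on $P'$ with $|f-\hat u|\le\delta$. Then there is a $(\Lambda',\cH')$-regular map $f'$ on $R$ with $f'=f$ on $P$ and $|f'-\hat u|\le\eta$.
\end{lemma}

\begin{proof}
Fix an open set $V$ with $P\subset V\Subset\inte P'$, and a compact neighborhood $Z\subset V$ of $P$. We may assume that $\hat u(0)=0$.

We begin with a single pair $(\hat u,f)$. If $\delta$ is small, then $f$ is injective on $V$ by Lemma \ref{lem:inj}. Also $f(V)\subset\hat u(Q_7)$, because $\hat u(Q_7)$ contains the ball of radius $\dist(x,\partial Q_7)/L$ about $\hat u(x)$. Hence $\hat u^{-1}\circ f$ is an embedding of $V$ within $L\delta$ of the identity. For small $\delta$, (EK) gives a homeomorphism $\vartheta$, equal to the identity outside $V$, with
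\[
\vartheta=\hat u^{-1}\circ f\ \text{ on }Z,\qquad |\vartheta-\id|\le\eta/(4L).
\]
These conditions fix $\delta$, and they do not involve $\Lambda$, $\cH$ or the pair. The embedding $\hat u\circ\vartheta$ of $Q_7$ preserves orientation and is PL near $P$. By (M), there is a PL embedding $f'$ of $Q_7$ with $f'=f$ on $P$ and $|f'-\hat u|\le\eta/2$. If the approximation in (M) is close enough, then $f'$ preserves orientation as well. On $R$ it therefore has finitely many affine pieces, each with positive determinant.

We now make the bounds uniform. Triangulate $\overline Q_7$ compatibly with $P'$ and $\cH$. Let $\mathcal E$ extend simplexwise affine maps from $P'$ to $\overline Q_7$ by assigning the value zero at the remaining vertices. This is a linear operator on a finite-dimensional space. If an admissible pair $(\hat u_1,f_1)$ is uniformly close enough to $(\hat u,f)$, then $f'+\mathcal E(f_1-f)$ solves the problem for $(\hat u_1,f_1)$. The constant and the finite set of hyperplanes needed for this depend only on $(\hat u,f)$.

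The set of admissible pairs is compact in the uniform norm, by the Arzel\`a--Ascoli theorem and the weak continuity of the Jacobian. Cover it by finitely many such neighborhoods. Let $\Lambda'$ be the largest of their constants, and let $\cH'$ be the union of their sets of hyperplanes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pl}]
Color the cubes of $\cW$ with $m=m(d)$ colors so that touching cubes have different colors. Put $t_i=\frac54-\frac{i}{8m}$ for $0\le i\le m$. For a map $f$ defined near $K$, write
\[
f^K(y)=\ell_K^{-1}\big(f(x_K+\ell_Ky)-u(x_K)\big).
\]

\emph{Choice of tolerances.} Given $K\in\cW$, a family $\mathcal F$ of other cubes touching $K$, and $1\le i\le m$, consider the sets
\begin{equation}\label{eq:config}
R=t_iK,\qquad P'=\bigcup_{K'\in\mathcal F}t_{i-1}K',\qquad P=R\cap\bigcup_{K'\in\mathcal F}t_iK' .
\end{equation}
In the variable $y$ they satisfy the hypotheses of Lemma \ref{lem:ext}, and only finitely many triples occur. Set $\eta_m=1$. Given $\eta_i$, let $\delta_i$ be the smallest $\delta$ that the lemma yields for these triples with $\eta=\eta_i$, and set $\eta_{i-1}=\min(\eta_i,\delta_i/2)$.

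\emph{Good cubes.} For each vertex $z$ of $\cS(\emptyset)$ choose a cube $K_z\in\cW$ that contains $z$. Let $w_0$ be affine on each simplex of $\cS(\emptyset)$, with
\[
w_0(z)=z\quad\text{if }z\in\Sigma,\qquad w_0(z)=z+\fint_{K_z}g\quad\text{otherwise}.
\]
If $z$ is a vertex of a simplex that meets $\frac54K$, then $K_z\subset K^*$, and so $|w_0(z)-z-\bar g_K|\le C\ell_Ka_K$. Hence $w_0$ satisfies \eqref{eq:pl2} on $\frac54K$. Since $g$ is Lipschitz, we also have $|g-\bar g_K|\le C\ell_Ka_K^{2/(d+2)}$ on $K^*$ when $a_K\le1$. Therefore there is $a_0=a_0(L)>0$ such that $a_K\le a_0$ implies
\[
|Dw_0-I|\le\tfrac12,\qquad |w_0-u|\le\eta_0\ell_K\qquad\text{on }t_0K .
\]
We call such cubes \emph{good}. Choose $c$ so small that every $K$ for which $K^*$ meets $\Sigma$ is good.

\emph{Induction over the colors.} Let $\cW_i$ consist of the good cubes and the cubes of color at most $i$. We construct continuous maps $w_i$ on $\bigcup_{K\in\cW_i}t_iK$ such that, for each $K\in\cW_i$,
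\begin{equation}\label{eq:ind}
w_i^K\text{ is }(\Lambda_i,\cH_i)\text{-regular on }[-\tfrac{t_i}2,\tfrac{t_i}2]^d,\qquad |w_i-u|\le\eta_i\ell_K\ \text{ on }t_iK,
\end{equation}
where $\Lambda_i$ and $\cH_i$ depend only on $L$. The map $w_0$ satisfies this for $i=0$.

Suppose that $w_{i-1}$ is given. We keep $w_i=w_{i-1}$ on $t_iK$ for $K\in\cW_{i-1}$. For $K\in\cW_i\setminus\cW_{i-1}$, use \eqref{eq:config} with $\mathcal F$ the set of cubes of $\cW_{i-1}$ that touch $K$. On the rescaled set $P'$ we have $|w_{i-1}^K-u^K|\le2\eta_{i-1}\le\delta_i$. Moreover, $w_{i-1}^K$ is regular there for a fixed finite set of hyperplanes, since the neighbors of $K$ have finitely many possible positions. Lemma \ref{lem:ext} now defines $w_i$ on $t_iK$, and the new values agree with the retained ones on the overlap $P$. The cubes $t_iK$ of a given color are disjoint, so $w_i$ is well defined and \eqref{eq:ind} holds.

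Set $w=w_m$ and $\cH=\cH_m$. Then \eqref{eq:pl1} follows from \eqref{eq:ind}. On good cubes $w=w_0$, which gives \eqref{eq:pl2} there and shows that $w=\id$ on $\Sigma$. On any other cube, $\bar g_K$ is the mean of $g$ over $K^*$. The left side of \eqref{eq:pl2} is then at most $C$ by \eqref{eq:pl1}, while $a_K>a_0$. So \eqref{eq:pl2} holds there too.
\end{proof}

\section{An incompressible cut-off}\label{sec:cutoff}

We now correct the Jacobian of $w$. It is essential that the constant in front of the gradient term in \eqref{eq:cut} does not depend on the width of the shell.

\begin{theorem}\label{thm:cut}
There is $\varepsilon=\varepsilon(L,h)>0$ such that, if $|u-\id|\le\varepsilon$ on $\overline Q_2$, then there is an incompressible Lipschitz map $v:\overline Q_2\to\R^d$ with
\[
v=u\ \text{ outside }U,\qquad v=\id\ \text{ on }\Sigma,\qquad |Dv|\le C,
\]
and
\begin{equation}\label{eq:cut}
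\int_U|Dv-I|^2\le C\int_U|Du-I|^2+C_h\int_U|u-\id|^2 .
\end{equation}
\end{theorem}

\begin{proof}
Take $\varepsilon\le ch$, let $w$ and $\cS=\cS(\cH)$ be given by Theorem \ref{thm:pl}, and put $J=\det Dw$.

\emph{Fluxes.} Let $H_t=u+t(w-u)$. For a face $F$ of $T\in\cS$ with outward unit normal $n$, define
\[
\phi_{T,F}=\int_0^1\!\!\int_F(w-u)\cdot(\cof DH_t)\,n\;dS\,dt .
\]
The vector $(\cof DH_t)n$ involves only derivatives tangent to $F$. Hence the integral is well defined, and $\phi_{T,F}=-\phi_{T',F}$ when $F=T\cap T'$. For smooth maps we have $\partial_t\det DH_t=\dive((\cof DH_t)^{\mathsf T}(w-u))$. We integrate this over $[0,1]\times T$ with a mollification of $u$ in place of $u$, and pass to the limit by the weak continuity of minors on $T$ and on its faces. Since $\det Du=1$, this gives
\begin{equation}\label{eq:div}
\sum_{F\subset\partial T}\phi_{T,F}=(J|_T-1)\,|T| .
\end{equation}
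The same identity holds on $Q_{r+h}$ with $\id$ in place of $w$. As $w=\id$ on $\Sigma$, it shows that the fluxes through $\Sigma$, taken from either side, add up to zero.

Set $e_K^2=a_K^2+\fint_K|Dg|^2$, and write $w-u=(w-\id-\bar g_K)-(g-\bar g_K)$. From \eqref{eq:pl1}, \eqref{eq:pl2} and the trace inequality on $T\subset K$ we obtain
\begin{equation}\label{eq:flux}
|\phi_{T,F}|\le C\int_F|w-u|\le C\ell_K^d\min(1,e_K).
\end{equation}

\emph{Removing the flux through $\Sigma$.} Consider the simplices that meet $\Sigma$ and lie on one given side of it. Because $\Sigma$ is connected, they form a connected graph under adjacency across faces. Their net fluxes through $\Sigma$ have sum zero, and the sum of the absolute values is at most $C\omega$, where $\omega=\int_\Sigma|g|$. We can therefore reroute these fluxes along a spanning tree of the graph. Doing this on both sides yields antisymmetric fluxes $\tilde\phi_{T,F}$ that satisfy \eqref{eq:div} and vanish for $F\subset\Sigma$. They differ from $\phi_{T,F}$ by at most $C\omega$, and only in cubes with $\ell_K\ge ch$.

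Define $\psi=\tilde\phi_{T,F}/|T_F|$ on $T_F$. Then $\Pi_2\psi=0$ and $1+\Pi_1\psi=J$. By \eqref{eq:flux},
\[
|\psi|\le C\min(1,e_K)+C_h\,\omega\qquad\text{on }K .
\]
We decrease $\varepsilon$ so that $C_h\omega\le1$. For every $\kappa>0$, the trace inequality gives $\omega^2\le\kappa\int_U|Dg|^2+C_{h,\kappa}\int_U|g|^2$. Choosing $\kappa$ small in terms of $h$ and $L$, and using \eqref{eq:sum} and \eqref{eq:pl2}, we find
\begin{equation}\label{eq:psi}
|\psi|\le C,\qquad \int_U\big(\psi^2+|Dw-I|^2\big)\le C\int_U|Dg|^2+C_h\int_U|g|^2 .
\end{equation}

\emph{The correction.} Theorem \ref{thm:jac} now applies, with constants that depend only on $L$. Set $v=w\circ\Phi^{-1}$ in $U$ and $v=u$ elsewhere. In $U$ we have $\det Dv=1$ and $|Dv|\le C$, and $v=\id$ on $\Sigma$. The statement on chains and \eqref{eq:pl1} give $|v-u|\le C\dist(\cdot,\partial U)$ in $U$. Thus $v$ is Lipschitz on $\overline Q_2$ and incompressible. Finally, a change of variables yields
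\[
\int_U|Dv-I|^2=\int_U\big|(Dw-D\Phi)(D\Phi)^{-1}\big|^2J\le C\int_U\big(|Dw-I|^2+|D\Phi-I|^2\big),
\]
and \eqref{eq:cut} follows from \eqref{eq:jac} and \eqref{eq:psi}.
\end{proof}

\section{Partial regularity of minimizers}\label{sec:reg}

With the cut-off in hand, we turn to the main result. In this section constants depend on $L$ and $W$.

\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$, let $W\in C^2(\R^{d\times d})$ satisfy \eqref{eq:qc}, and let $u$ be a minimizer on $\Omega$ with $|Du|\le L$. There is an open set $\Omega_0\subset\Omega$ such that $u\in C^{1,\alpha}_{\rm loc}(\Omega_0)$ for every $\alpha<1$, and
\[
\dim_H(\Omega\setminus\Omega_0)\le d-\delta,
\]
where $\delta>0$ depends only on $L$ and $W$.
\end{theorem}

\subsection{A Caccioppoli inequality}

\begin{lemma}\label{lem:cacc}
For every $\theta>0$ there are $\varepsilon_\theta,C_\theta>0$ with the following property. Let $u$ be a minimizer on $Q_{4\rho}$ with $|Du|\le L$. Let $a$ be an affine map with $A=Da\in\SL$, $|A|\le4L$ and $|u-a|\le\varepsilon_\theta\rho$ on $Q_{4\rho}$. Then
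\begin{equation}\label{eq:cacc}
\fint_{Q_\rho}|Du-A|^2\le\theta\fint_{Q_{4\rho}}|Du-A|^2+\frac{C_\theta}{\rho^2}\fint_{Q_{4\rho}}|u-a|^2 .
\end{equation}
\end{lemma}

\begin{proof}
By scaling we take $\rho=1$. The map $\tilde u=a^{-1}\circ u$ is incompressible, with $|D\tilde u|\le C$ and $|\tilde u-\id|\le C\varepsilon_\theta$. For small $\varepsilon_\theta$ it is injective on $Q_3$ by Lemma \ref{lem:inj}, and a degree argument gives $\tilde u(\overline Q_2)\subset Q_{5/2}\subset\tilde u(Q_3)$. By (R), the gradient of $\tilde u^{-1}$ is bounded on the convex set $Q_{5/2}$. Hence $\tilde u$ is $C$-bi-Lipschitz on $\overline Q_2$.

Let $h\le1/2$ be a power of two, to be chosen. The set $Q_2\setminus Q_1$ is made up of $1/(2h)$ shells of the kind used in Section \ref{sec:whitney}. We select one, $U=Q_{r+2h}\setminus\overline Q_r$, with
\begin{equation}\label{eq:shell}
\int_U|Du-A|^2\le2h\int_{Q_2}|Du-A|^2 .
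\end{equation}
Apply Theorem \ref{thm:cut} to $\tilde u$ and compose the result with $a$. We obtain an incompressible map $v$ with $|Dv|\le C$, equal to $u$ outside $U$ and to $a$ on $\partial Q_{r+h}$, such that
\[
\int_U\big(|Dv-A|^2+|Du-A|^2\big)\le B:=C\int_U|Du-A|^2+C_h\int_U|u-a|^2 .
\]

Put $W_A(X)=W(X)-W(A)-W'(A):(X-A)$. Then $|W_A(X)|\le C|X-A|^2$ for $|X|\le C$. The integral of the subtracted terms depends only on boundary values, so we may use $W_A$ in place of $W$ both in \eqref{eq:qc} and in the definition of a minimizer. Comparing $u$ with the map that equals $a$ in $Q_{r+h}$ and $v$ outside, we get
\[
\int_{Q_{r+2h}}W_A(Du)\le CB .
\]
Next we apply \eqref{eq:qc} to $v$ on $Q_{r+h}$. Since $v=u$ on $Q_r$,
\[
\gamma\int_{Q_r}|Du-A|^2\le\int_{Q_{r+h}}W_A(Dv)\le\int_{Q_{r+2h}}W_A(Du)+CB\le CB .
\]
In view of \eqref{eq:shell}, we obtain \eqref{eq:cacc} by choosing first $h$ and then $\varepsilon_\theta$ small.
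\end{proof}

\subsection{Decay of the excess}

The linearized problem is a system of Stokes type. For $A\in\SL$ write $\mathbb C_A[X,Y]=W''(A)[AX,AY]$.

\begin{lemma}\label{lem:lin}
Let $A\in\SL$ with $|A|\le4L$. Suppose that $\zeta\in H^1(Q_1;\R^d)$ has $\dive\zeta=0$, and that $\int\mathbb C_A[D\zeta,D\varphi]=0$ for all divergence-free $\varphi\in C_c^\infty(Q_1;\R^d)$. Then $\zeta$ is smooth and
\[
\sup_{Q_{1/2}}\big(|D\zeta|+|D^2\zeta|\big)\le C\|\zeta\|_{L^2(Q_1)} .
\]
\end{lemma}

\begin{proof}
Let $\Psi_t$ be the flow of a divergence-free test field $\varphi$. Using $A\Psi_t$ in \eqref{eq:qc} and letting $t\to0$ gives $\int\mathbb C_A[D\varphi,D\varphi]\ge c\int|D\varphi|^2$. Given orthogonal vectors $p,\xi$ and $\chi\in C_c^\infty(Q_1)$, take for $\varphi$ the divergence of the skew-symmetric field $s^{-2}\chi\sin(s\,\xi\cdot x)(p\otimes\xi-\xi\otimes p)$ and let $s\to\infty$. This yields
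\[
p\cdot M(\xi)p:=\mathbb C_A[p\otimes\xi,p\otimes\xi]\ge c|p|^2|\xi|^2\qquad\text{whenever }p\cdot\xi=0,
\]
where $M(\xi)$ is symmetric and quadratic in $\xi$. Hence the determinant of $\left(\begin{smallmatrix}M(\xi)&\xi\\ \xi^{\mathsf T}&0\end{smallmatrix}\right)$, a homogeneous polynomial of degree $2d-2$, has no real zero $\xi\ne0$.

By de Rham's theorem there is a distribution $\pi$ with $M(\partial)\zeta+\nabla\pi=0$. Together with $\dive\zeta=0$ and Cramer's rule, this shows that each component of $\zeta$ solves a scalar homogeneous elliptic equation with constant coefficients. The coefficients range over a compact set of elliptic operators, so the interior estimates for such equations give the result.
\end{proof}

Define the excess
\[
E(u;x,\rho)=\fint_{Q_\rho(x)}\Big|Du-\fint_{Q_\rho(x)}Du\Big|^2 .
\]

\begin{lemma}\label{lem:decay}
For every $\alpha\in(0,1)$ there are $\tau\in(0,1)$ and $\varepsilon_0>0$ such that, if $u$ is a minimizer on $Q_\rho(x)$ with $|Du|\le L$ and $E(u;x,\rho)<\varepsilon_0$, then
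\[
E(u;x,\tau\rho)\le\tau^{2\alpha}E(u;x,\rho).
\]
\end{lemma}

\begin{proof}
We take $x=0$ and $\rho=1$. Let $u_k$ be minimizers with $|Du_k|\le L$ and $0<\lambda_k^2=E(u_k;0,1)\to0$, and put $\rho_j=\frac12 4^{-j}$. We will show that, along a subsequence,
\begin{equation}\label{eq:goal}
\limsup_{k\to\infty}\lambda_k^{-2}E(u_k;0,\rho_j)\le C_*\rho_j^2\qquad\text{for all }j,
\end{equation}
where $C_*$ depends only on $L$ and $W$. The lemma then follows by contradiction, with $\tau=\rho_j$ chosen so that $C_*\tau^2<\tau^{2\alpha}$.

Let $A_k\in\SL$ be a matrix closest to the mean of $Du_k$. Since $Du_k$ takes values in $\SL$, this distance is at most $\lambda_k$, and $|A_k|\le3L$. After adding a constant to $u_k$, we write
\[
u_k(x)=A_kx+\lambda_kz_k(x),\qquad \int_{Q_1}z_k=0,\qquad \fint_{Q_1}|Dz_k|^2\le2 .
\]
Along a subsequence, $A_k\to A$, and $z_k\to z$ weakly in $H^1$ and strongly in $L^2$. Also $u_k\to Ax$ uniformly. Expanding $\det Du_k=1$ gives $|\tr(A_k^{-1}Dz_k)|\le C\lambda_k|Dz_k|^2$, so $\zeta=A^{-1}z$ is divergence-free.

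Let $\varphi\in C_c^\infty(Q_1;\R^d)$ be divergence-free, and set $Y(y)=A\varphi(A^{-1}y)$. Then $\dive Y=0$, and $Y\circ u_k$ has compact support in $Q_1$ for large $k$. Composing $u_k$ with the flow of $Y$ produces admissible competitors. Differentiating their energy, we find
\[
\int_{Q_1}\frac{W'(Du_k)-W'(A_k)}{\lambda_k}:D(Y\circ u_k)=0 .
\]
The first factor equals $\int_0^1W''(A_k+t\lambda_kDz_k)\,dt\;Dz_k$. Its coefficient is bounded and tends to $W''(A)$ in measure, so this factor converges weakly in $L^2$ to $W''(A)Dz$. The second factor converges strongly in $L^2$ to $AD\varphi$. Thus Lemma \ref{lem:lin} applies to $\zeta$, and $|Dz|+|D^2z|\le C$ on $Q_{1/2}$.

The matrix $D\zeta(0)$ has trace zero. Therefore the affine maps
\[
a_k(x)=\lambda_kz(0)+A_k\exp\big(\lambda_kD\zeta(0)\big)x
\]
have $Da_k\in\SL$. Moreover, $u_k-a_k\to0$ uniformly, and $\lambda_k^{-1}(u_k-a_k)\to z-z(0)-Dz(0)x$ in $L^2$. Define
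\[
e_j=\rho_j^{-2}\limsup_{k\to\infty}\lambda_k^{-2}\fint_{Q_{\rho_j}}|Du_k-Da_k|^2 .
\]
Then $e_0\le C$. For fixed $j\ge1$ and large $k$, we may use Lemma \ref{lem:cacc} with $\rho=\rho_j$, $a=a_k$ and $\theta=1/32$. With Taylor's theorem for $z$, it gives $e_j\le\frac12e_{j-1}+C$. Hence $e_j\le C_*$ for all $j$, which implies \eqref{eq:goal}.
\end{proof}

\subsection{The singular set}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Omega_0$ be the set of $x\in\Omega$ at which $E(u;x,\rho)\to0$ as $\rho\to0$. Fix $\alpha<1$, and suppose that $E(u;x,\rho)<\varepsilon_0$ for some $Q_\rho(x)\Subset\Omega$. The same inequality holds at all $x'$ near $x$. Iterating Lemma \ref{lem:decay} gives $E(u;x',\sigma)\le C_\alpha(\sigma/\rho)^{2\alpha}$ for $\sigma\le\rho$. By Campanato's theorem, $Du$ is $C^{0,\alpha}$ near $x$. It follows that $x\in\Omega_0$, that $\Omega_0$ is open, and that $u\in C^{1,\alpha}_{\rm loc}(\Omega_0)$ for every $\alpha<1$.

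As in \cite{KM}, we bound the dimension through porosity. We claim that there is $\kappa=\kappa(L,W)>0$ such that every $Q_\rho(x)\subset\Omega$ contains a cube $Q_{\kappa\rho}(y)\subset\Omega_0$. If not, rescaling gives minimizers $u_k$ on $Q_1$, with $|Du_k|\le L$ and $u_k(0)=0$, whose regular sets contain no cube $Q_{1/k}(y)$. A subsequence converges uniformly to a Lipschitz map $u_\infty$, which is incompressible by the weak continuity of the Jacobian. Choose a point $y$ at which $u_\infty$ is differentiable with $Du_\infty(y)\in\SL$ and $|Du_\infty(y)|\le L$. Let $a$ be the tangent affine map at $y$.

Take $\varepsilon_0$ from Lemma \ref{lem:decay} with $\alpha=1/2$. Choose $\theta$, and then $\varepsilon\le\varepsilon_\theta$, so that
\[
4L^2\theta+C_\theta\varepsilon^2<2^{-d}\varepsilon_0 .
\]
There is $\sigma>0$ with $Q_{4\sigma}(y)\Subset Q_1$ such that $|u_k-a|\le\varepsilon\sigma$ on $Q_{4\sigma}(y)$ for all large $k$. Lemma \ref{lem:cacc} gives $E(u_k;y,\sigma)<2^{-d}\varepsilon_0$, and hence $E(u_k;y',\sigma/2)<\varepsilon_0$ for all $y'\in Q_{\sigma/2}(y)$. So $Q_{\sigma/2}(y)$ lies in the regular set of $u_k$ for all large $k$. This contradiction proves the claim.

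Fix an integer $N\ge3/\kappa$. If a closed cube in $\Omega$ is divided into $N^d$ equal closed cubes, then at least one of them lies in $\Omega_0$. Repeating this $j$ times, we cover the singular points of the cube by $(N^d-1)^j$ cubes of relative side $N^{-j}$. Therefore
\[
\dim_H(\Omega\setminus\Omega_0)\le\frac{\log(N^d-1)}{\log N}<d .\qedhere
\]
\end{proof}

The theorem covers the two standard models of rubber elasticity.

\begin{corollary}
Let $W(X)=\gamma|X|^2+\beta|\cof X|^2$ with $\gamma>0$ and $\beta\ge0$. Every Lipschitz minimizer of this neo-Hookean or Mooney--Rivlin energy on an open subset of $\R^3$ is $C^{1,\alpha}$, for all $\alpha<1$, outside a relatively closed set of Hausdorff dimension less than three.
\end{corollary}

\begin{proof}
If $v=Ax$ on $\partial Q_1$, then $Dv$ has mean $A$ and $\cof Dv$ has mean $\cof A$. Expanding the squares gives \eqref{eq:qc}, and Theorem \ref{thm:main} applies.
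\end{proof}

\end{document}
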